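\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathscr P}}
\newcommand{\EE}{{\mathscr E}}
\newcommand{\II}{{\mathcal I}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\FillRad}{FillRad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The asymptotically sharp filling radius inequality]
{Entropy, Morse theory and the asymptotically sharp filling radius inequality}
\author{Claude}
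\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the best constant in Gromov's inequality
$\FillRad(M)\le c(n)\Vol(M)^{1/n}$ for closed Riemannian $n$-manifolds is
$c(n)=\sqrt{\pi n/(32e)}+O(\sqrt{\log n})$. Thus, up to a factor tending
to~$1$ with the dimension, the round sphere has the largest filling radius
among manifolds of given volume, orientable or not. We fill the manifold
inside its space of probability measures, using only measures that come
arbitrarily close to satisfying a sharp inequality between mutual
information and Fisher information. The filling is first obtained with a
poor constant. The constant is then improved in small steps by Morse
theory, applied to all families of metrics at once.
\end{abstract}

\maketitle
\tableofcontents

This paper finds the leading term, in high dimension, of the best constant
in the filling radius inequality. It is the term suggested by the round
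sphere. The upper bound is explicit in every dimension and does not depend
on orientability.

\section{Recent history}

M.~Gromov \cite{Gr} bounded the filling radius of a closed Riemannian
$n$-manifold by a dimensional constant times the $n$-th root of its volume.
His proof rests on an isoperimetric inequality in $L^\infty$, for which
S.~Wenger \cite{We} later found a short argument. L.~Ambrosio and M.~Katz
\cite{AK} built a theory of metric currents modulo~$p$, and used it with
the Ekeland principle to obtain the bound in every Banach space, without
assuming orientability. The constants in these proofs grow faster than
exponentially with~$n$.

Local and metric versions are due to L.~Guth \cite{Gu} and to
Y.~Liokumovich, B.~Lishak, A.~Nabutovsky and R.~Rotman \cite{LLNR}.
P.~Papasoglu \cite{Pa} introduced an induction on almost minimal separating
hypersurfaces. Refining it, Nabutovsky \cite{Na} reached the constant
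$(n!/2)^{1/n}\le n/2$, and recorded the expectation that the true order
is~$\sqrt n$. His is the best published bound known to us, and it is the
one used in recent work such as~\cite{Is}.

\section{The constant in Gromov's inequality}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension
$n\ge1$, with distance~$d$. Homology is singular, with coefficients in
$\Z_2$. If $M$ is oriented, everything below also holds with coefficients
in~$\Z$.

Two radii have to be distinguished. Gromov's $\FillRad(M)$ is the infimum
of the $r$ such that $[M]$ vanishes in the $r$-neighbourhood of the image
of $M$ under the embedding $x\mapsto d(x,\cdot)\in L^\infty(M)$. The
invariant $r(M)$ of \cite{AK} requires instead that, for \emph{every}
isometric embedding of $M$ in a Banach space, the image bound a rectifiable
current modulo~$2$ in its $r$-neighbourhood.

Let $c(n)$ be the least constant for which $\FillRad(M)\le
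c(n)\Vol(M)^{1/n}$ always holds. For the unit sphere, Katz \cite{Ka} proved
$\FillRad(S^n)=\frac12\arccos(-\frac1{n+1})>\frac\pi4$, and Stirling's
formula gives $\Vol(S^n)\sim\sqrt2\,(2\pi e/n)^{n/2}$. Hence
\begin{equation}\label{lower}
c(n)\ \ge\ \frac{\FillRad(S^n)}{\Vol(S^n)^{1/n}}
=\frac\pi4\sqrt{\frac n{2\pi e}}\,\bigl(1+O(1/n)\bigr).
\end{equation}

\section{Summary of results}

Our main theorem matches \eqref{lower}.

\begin{theorem}\label{main}
Every closed connected Riemannian $n$-manifold satisfies
\begin{equation}\label{main1}
\FillRad(M)\le\Bigl(\frac\pi4\sqrt n+\sqrt{\log(8n+8)}\Bigr)
\frac{\Vol(M)^{1/n}}{\sqrt{2\pi e}}
\end{equation}
and
\begin{equation}\label{main2}
r(M)\le\frac\pi2\sqrt{\frac n{2\pi e}}\,\Vol(M)^{1/n}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
We have $c(n)=\sqrt{\pi n/(32e)}+O(\sqrt{\log n})$. Equivalently, for an
absolute constant $C$ and all $n\ge2$, if $\Vol(M)\le\Vol(S^n)$ then
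\[
\FillRad(M)\le\Bigl(1+C\sqrt{\tfrac{\log n}{n}}\Bigr)\FillRad(S^n).
\]
\end{corollary}

\begin{remark}
We do not prove that the round sphere is exactly extremal in a given
dimension. The constant in \eqref{main2} has the optimal order, since
$r(\R P^n)\ge\pi/6$ by the comparison with the systole in \cite{Gr,AK}, but
we do not claim that its leading term is optimal.
\end{remark}

Both bounds come from a single filling. Let $P$ be the space of Borel
probability measures on $M$, with the weak topology. It contains $M$ as the
set of Dirac masses. A \emph{partition} is a finite family $p=(p_i)$ of
smooth positive functions on $M$ with sum~$1$. Its Fisher tensor, and its
mutual information with respect to $\nu\in P$, are
\[
J_p=\sum_i\frac{dp_i^2}{p_i},\qquad
I_p(\nu)=\sum_i\int p_i\log\frac{p_i}{\int p_i\,d\nu}\,d\nu .
\]

\begin{definition}
Put $t=\Vol(M)^{2/n}/(2\pi e)$. We denote by $\EE$ the set of $\nu\in P$
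such that
\begin{equation}\label{efro}
I_p(\nu)\le\frac n2\log\Bigl(1+\frac tn\int\tr_gJ_p\,d\nu\Bigr)
\qquad\text{for all partitions $p$.}
\end{equation}
\end{definition}

The set $\EE$ is compact and contains $M$. For the Gaussian measure with
covariance $t\,\mathrm{Id}$ on $\R^n$, \eqref{efro} is an inequality of
S.~Efroimovich \cite{Ef}.

\begin{theorem}\label{measures}
The class $[M]$ vanishes in every neighbourhood of $\EE$ in $P$.
\end{theorem}

Sections \ref{prelim}--\ref{sfill} and the Appendix prove
Theorem~\ref{measures}. We first obtain a filling for which \eqref{efro}
holds with a small factor $s$ in front of $I_p$, and then raise $s$ towards
$1$ in steps of a fixed size. Each step uses the previous one for new
metrics, built from the Fisher tensors under consideration. For this reason
the induction runs over all families of metrics on $M$.
Section~\ref{smean} shows that two independent points with law $\nu\in\EE$
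are at mean distance at most $\frac\pi2\sqrt{nt}$, and rarely much farther.
Theorem~\ref{main} follows in Section~\ref{sradius}.

Several of the ideas have earlier sources. Thickening a metric space by its
probability measures is studied in \cite{AAF}, and the relation between
the filling radius and Vietoris--Rips complexes in \cite{LMO}. We use an
index bound as Andreotti and Frankel do \cite{AF}. Our initial inequality
is a relative of Gromov's Gaussian waist theorem \cite{Gr2}, and the
estimates of Section~\ref{sindex} are in the manner of Stam \cite{St}. The
passage from \eqref{efro} to distances is modelled on Otto--Villani
\cite{OV} and Bakry--Ledoux \cite{BL}. The last step uses a connectivity
criterion found in Kahle \cite{Kah}; compare \cite{ABV} for spheres.

\section{Preliminary definitions}\label{prelim}

\subsection{Entropy power}
Let $\PP\subset P$ be the set of measures with a positive continuous
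density, with the topology of uniform convergence of densities. A
\emph{tangent function} at $\nu\in\PP$ is a continuous $\phi$ with
$\int\phi\,d\nu=0$. We write $\|\phi\|$ for the norm in $L^2(\nu)$. For a
function $\Phi$ on $\PP$, the first two derivatives of
$\tau\mapsto\Phi((1+\tau\phi)\nu)$ at $0$ are denoted by $\Phi'(\phi)$ and
$\Phi''(\phi)$.

For a map $F$ from $M$ to a Euclidean space, let
$\Var_\nu F=\int|F|^2d\nu-|\int F\,d\nu|^2$. Its second derivative is
$-2|\int\phi F\,d\nu|^2$. On functions of mean zero, the quadratic form
$|\int\phi F\,d\nu|^2$ has trace $\Var_\nu F$.

The entropy and the entropy power of $\nu$ in a metric $g$ are
\[
H_g(\nu)=-\int\log\frac{d\nu}{d\vol_g}\,d\nu,\qquad
N_g(\nu)=\frac{1}{2\pi e}\exp\frac{2H_g(\nu)}n .
\]
Jensen's inequality and the inequality of arithmetic and geometric means
give, for any two metrics $g,g'$,
\begin{equation}\label{amgm}
N_g\le\frac{\Vol(M,g)^{2/n}}{2\pi e},\qquad
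nN_{g'}\le N_g\int\tr_gg'\,d\nu .
\end{equation}
Since $H_g''(\phi)=-\|\phi\|^2$, every affine function $A$ of $\nu$
satisfies
\begin{equation}\label{hessN}
-(N_gA)''(\phi)=\tfrac2nN_gA\,\|\phi\|^2\qquad\text{if }H_g'(\phi)=0 .
\end{equation}

\subsection{Sets that fill}
A \emph{parameter space} $Q$ is a point or a finite product of spheres of
positive dimension. We put $q=\dim Q$. A function on $Q\times\PP$ is
\emph{regular} if it is continuous, and smooth on $Q\times E$ for each
finite-dimensional affine slice $E$ of $\PP$. Primes on such functions
refer to the variable $\nu$ only.

An open set $\Omega\subset Q\times\PP$ is \emph{admissible} if, for some
$\eps>0$, it contains all $(a,\nu)$ with $\min_x\int d(x,\cdot)\,d\nu<\eps$.
Choose a continuous family $\nu_{a,x}\in\PP$ with
$\int d(x,\cdot)\,d\nu_{a,x}<\eps$. The map $(a,x)\mapsto(a,\nu_{a,x})$
sends $[Q\times M]$ to a class in $H_{q+n}(\Omega)$. By linear homotopy,
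this class does not depend on the choices made.

\begin{definition}
We say that $\Omega$ \emph{fills} if it is admissible and this class is
zero.
\end{definition}

Any open set containing a set that fills also fills.

\section{Morse theory, selection}

\begin{lemma}\label{morse}
Let $X,Z_1,\dots,Z_k$ be regular functions, $k\ge0$, and let $\Omega$ be
the set where all $Z_i<0$. Assume that at each point of
$\Omega\cap\{X>0\}$, and for all $\lambda_i\ge0$, the form
$(X+\sum\lambda_iZ_i)''$ is positive definite on a space of tangent
functions of codimension at most~$n$. If a $(q+n)$-cycle in
$\Omega\cap\{X<0\}$ bounds in $\Omega$, then it bounds in $\{X<\eps\}$ for
every $\eps>0$.
\end{lemma}

\begin{proof}
The bounding chain has compact image. Using a fine partition of unity on
$\PP$, we move the chain and the cycle by a small linear homotopy into
$Q\times E$, where $E$ is the relative interior of a convex polytope in
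$\PP$. Append to the $Z_i$ the affine functions defining the facets of $E$.
By Sard's theorem, after adding small generic positive constants to the
$Z_i$, the differentials of those $Z_i$ that vanish at any given point are
independent.

On the set where all the new $Z_i$ are negative, consider
\[
W=X-\tau\sum_i\log(-Z_i).
\]
This function is proper and bounded below. For small $\tau>0$, the cycle
lies in $\{W<\eps/4\}$, and $\{W\le3\eps/4\}\subset\{X<\eps\}$. Moreover,
for small $\tau$, every critical point with $W\ge\eps/4$ has $X>0$.
Otherwise some $-Z_i$ would be at most $e^{-c/\tau}$ at such a point, with
$c>0$ fixed. Then the multipliers $\lambda_i=\tau/(-Z_i)$ in the equation
$dX+\sum\lambda_i\,dZ_i=0$ would be unbounded as $\tau\to0$, contrary to
independence.

At these critical points $W''\ge(X+\sum\lambda_iZ_i)''$. So the sum of the
index and the nullity of $W$ on $Q\times E$ is at most $q+n$. Perturb $W$
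slightly to a Morse function. A sublevel set containing the chain is then
obtained from one at a level close to $\eps/2$ by attaching cells of
dimension at most $q+n$. Such attachments are injective on $H_{q+n}$.
\end{proof}

\begin{lemma}\label{select}
Let $\Phi_0,\dots,\Phi_m$, $m\ge1$, be continuous on $Q\times\PP$, and let
$\eps>0$. If
\[
\Omega'=\Bigl\{(a,\xi,\nu)\in Q\times S^m\times\PP:\
\sum_l\xi_l^2\,\Phi_l(a,\nu)<\eps\Bigr\}
\]
fills, then $\{\max_l\Phi_l<2\eps\}\subset Q\times\PP$ fills.
\end{lemma}

\begin{proof}
Let $\xi(a,\nu)\in S^m$ be the unit vector with coordinates proportional to
$(\Phi_l-\max_j\Phi_j+\eps)_+$. The set
$\Omega=\{(a,\nu):(a,\xi(a,\nu),\nu)\in\Omega'\}$ is admissible and is
contained in $\{\max\Phi_l<2\eps\}$.

Let $Y$ be the graph of $\xi(\cdot,\cdot)$, and let $O$ be the part of
$\Omega'$ lying over $\Omega$. Then $O$ is an open neighbourhood of
$Y\cap\Omega'$. The Thom class of the diagonal of $S^m\times S^m$ pulls
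back to $H^m(O,O\setminus Y;\Z)$. Excision, the cap product with this
class, and projection give a homomorphism
\[
H_{q+m+n}(\Omega')\to H_{q+m+n}(O,O\setminus Y)\to H_{q+n}(O)\to
H_{q+n}(\Omega).
\]
Represent $[Q\times S^m\times M]$ by a family $\nu_{a,x}$ independent of
$\xi$. The preimage of $Y$ in $Q\times S^m\times M$ is a graph over
$Q\times M$. By naturality, the homomorphism sends
$[Q\times S^m\times M]$ to $\pm[Q\times M]$. Hence $\Omega$ fills.
\end{proof}

\section{Tests and their information}

Until the end of the induction we fix $b_0,p_*,\zeta\in(0,1)$ and
$s_1\in(\frac12,1)$. The letters $c,C$ denote positive constants depending
only on these four numbers and on~$n$. A further parameter
$\eta\in(0,\frac1{16})$ will be taken small in terms of the same data.

\begin{definition}
A \emph{test} $\kappa$ consists of a smooth map $F$ from $M$ to a Euclidean
space and of finitely many quadruples $(\theta_k,b_k,p^k,G_k)$. Here
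$\theta_k\ge0$, $\sum\theta_k=1$, $b_k\ge b_0$, $p^k$ is a partition with
all $p^k_i\ge p_*$, and $G_k$ is a smooth map from $M$ to a Euclidean
space. In a \emph{family} of tests over $Q$, the data $F,\theta_k,G_k$
depend smoothly on the parameter and the other data are constant.
\end{definition}

For $x\in M$, let $m_{k,x}$ be the product of the discrete distribution
$p^k(x)$ and the Gaussian with mean $G_k(x)$ and identity covariance. We
call a point $(i,z)$ of its sample space an \emph{output}. The Fisher
tensor of $x\mapsto m_{k,x}$ is $J_k=J_{p^k}+|dG_k|^2$. The \emph{tensor of
the test} is the quadratic form
\[
h_\kappa=|dF|^2+\sum_k\theta_kb_kJ_k .
\]

Write $\KL$ for relative entropy. For a finite positive measure $\mu$ on
$M$, put
\[
\bar m_k=\frac1{\mu(M)}\int m_{k,x}\,d\mu,\quad
K_\mu(x)=\sum_k\theta_k\KL(m_{k,x}\,|\,\bar m_k),\quad
I(\mu)=\int K_\mu\,d\mu .
\]
The mutual information $I$ is too sensitive to sets of small measure for
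our purposes. We replace it by
\begin{equation}\label{defI}
\II_\kappa(\nu)=\inf_\omega\Bigl\{I(\omega\nu)+
\frac1\eta\int(\omega\log\omega-\omega+1)\,d\nu\Bigr\},
\end{equation}
where $\omega$ runs over the positive continuous functions. Clearly
$0\le\II_\kappa\le I$.

The infimum is attained at a unique $\omega$, as stated below. Consider the
joint measure $\omega(x)\,d\nu(x)\,dm_{k,x}$. For $\phi\in L^2(\nu)$, let
$\psi_k$ be the conditional expectation of $\phi$ given the output, and put
\begin{gather*}
T_k\phi(x)=\int\psi_k\,dm_{k,x},\qquad
\rho_k(\phi)=\int\phi\,T_k\phi\;\omega\,d\nu,\\
W_k(\phi)=\int\phi^2\omega\,d\nu-\rho_k(\phi).
\end{gather*}
Thus $\rho_k(\phi)$ and $W_k(\phi)$ are the squared norms of $\psi_k$ and
of $\phi-\psi_k$ for the joint measure. The next lemma is proved in the
Appendix.

\begin{lemma}\label{info}
Let $\kappa$ be a test and $\nu\in\PP$.
\begin{itemize}
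\item[(a)] There is a unique minimizer $\omega$ in \eqref{defI}. It
satisfies $\omega=\exp(-\eta K_{\omega\nu})\le1$, and
$\II_\kappa(\nu)=\eta^{-1}\int(1-\omega)\,d\nu$. In a family of tests,
$\II_\kappa$ is a regular function. If all $G_k$ vanish, then
$\II_\kappa\ge p_*^\eta I$.
\item[(b)] $-\II_\kappa''(\phi)\le(1-\eta)^{-1}\sum\theta_k\rho_k(\phi)
\le2\|\phi\|^2$.
\item[(c)] $d\omega^2\le C\eta\,\omega\,h_\kappa$ as quadratic forms.
\item[(d)] Let $f$ be smooth, $|f|\le1$, $\lambda_k^2\le1/b_0$ and
$0<\tau\le1$. If $\kappa'$ is obtained by replacing each $G_k$ by
$(G_k,\tau\lambda_kf)$, then
\[
\II_{\kappa'}(\nu)\ge\II_\kappa(\nu)
+\frac{\tau^2}2\sum\theta_k\lambda_k^2W_k(f)-C\tau^3 .
\]
\item[(e)] If $\|\phi\|=1$, $\int\omega\,d\nu\ge\frac12$ and $L>1$, then
$\omega\sum\theta_kT_k\phi=u_1+u_2$, where $|u_1|\le2L$ and
$\|u_2\|^2\le1/(\eta\log L)$.
\item[(f)] For a given family of tests, the functions $\omega$ and
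$T_k\phi$, $\|\phi\|\le1$, are smooth and bounded in $C^2(M)$, uniformly in
the parameter and in $\nu$. In a given dimension of the targets,
$\II_\kappa(\nu)$ is uniformly continuous in the $G_k$ on bounded subsets
of $C^0$, uniformly in $\nu$ and the $\theta_k$.
\end{itemize}
\end{lemma}

\section{The initial inequality}

Let $\ell(b)=b-1-\log b$ for $0<b\le1$, and $\ell(b)=0$ for $b\ge1$. Then
\begin{equation}\label{legendre}
\log(1+u)=\min_{0<b\le1}\bigl(\ell(b)+bu\bigr)\qquad(u\ge0).
\end{equation}
For $0<s<1$ put $\zeta_s=\zeta s^2$, and define
\begin{align*}
B_s(\kappa,\nu)&=\Var_\nu F+2s\,\II_\kappa(\nu)-n\sum\theta_k\ell(b_k),\\
\Phi_s(\kappa,g,\nu)&=B_s-(1+\zeta_s)N_g\int\tr_gh_\kappa\,d\nu-\zeta_s,\\
X_s(\kappa,g,\nu)&=B_s-(1+\zeta_s)\,nN_g-\zeta_s .
\end{align*}
If $h_\kappa\le g$, then $X_s\le\Phi_s$. We shall propagate the following
statement.

\begin{itemize}
\item[$(S_s)$] \emph{For every parameter space $Q$, every smooth family of
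metrics $g_a$, any finitely many families of tests $\kappa_l(a)$, and every
$\eps>0$, the set $\{\max_l\Phi_s(\kappa_l(a),g_a,\nu)<\eps\}$ fills.}
\end{itemize}

Put $s_0=b_0p_*/4$ and
$\tilde F=\bigl(F,(\sqrt{\theta_kb_k}\,(p^k,G_k))_k\bigr)$. By convexity of
relative entropy,
\[
I(\nu)\le\sum\theta_k\iint\KL(m_{k,x}|m_{k,y})\,d\nu\,d\nu
\le\sum\theta_k\Bigl(\frac2{p_*}\Var_\nu p^k+\Var_\nu G_k\Bigr).
\]
Therefore
\begin{equation}\label{crude}
|d\tilde F|^2\le h_\kappa,\qquad
B_s\le\frac s{s_0}\Var_\nu\tilde F\quad\text{for }s\ge s_0 .
\end{equation}
In particular, in any family, $\Phi_s$ and $X_s$ are negative near the
Dirac masses.

\begin{lemma}\label{reduce}
Let $s\ge s_0$. Assume that $\{X_s<\eps\}$ fills for every $\eps>0$ and for
all families of tests and metrics, over any $Q$, that satisfy
$h_{\kappa(a)}\le g_a$. Then $(S_s)$ holds.
\end{lemma}

\begin{proof}
Let $g_a$ and $\kappa_0,\dots,\kappa_m$ be given. We may assume $m\ge1$.
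For $\xi\in S^m$, form a test $\kappa$ whose map is $(\xi_lF_l)_l$ and whose
quadruples are those of all the $\kappa_l$, with the weights of $\kappa_l$
multiplied by $\xi_l^2$. Then $h_\kappa=\sum\xi_l^2h_{\kappa_l}$, and
$\II_\kappa\ge\sum\xi_l^2\II_{\kappa_l}$ by \eqref{defI}.

Let $g'=h_\kappa+\eps'g_a$ with $\eps'>0$. This is a family of metrics over
$Q\times S^m$, and \eqref{amgm} gives
\[
\sum\xi_l^2\,\Phi_s(\kappa_l,g_a,\nu)\le X_s(\kappa,g',\nu)
+2n\eps'N_{g_a}(\nu).
\]
The last term is uniformly small for small $\eps'$. The assumption and
Lemma~\ref{select} now give $(S_s)$.
\end{proof}

\begin{proposition}\label{start}
The statement $(S_{s_0})$ holds.
\end{proposition}

\begin{proof}
Consider families with $h_\kappa\le g_a$, so that $\tilde F$ is
$1$-Lipschitz for $g_a$. Let $\nu_{a,x}$ be the probability measure
proportional to $\exp(-d_{g_a}(x,\cdot)^2/2u)\vol_{g_a}$. In normal
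coordinates one finds, uniformly as $u\to0$,
\[
N_{g_a}(\nu_{a,x})\sim u,\qquad
\Var_{\nu_{a,x}}\tilde F\le\int d_{g_a}(x,\cdot)^2\,d\nu_{a,x}\sim nu .
\]
Fix a small $u$, and then a small $\eps'>0$, so that the regular function
\[
X=\frac n2\log\frac{\Var_\nu\tilde F+\eps'}{(1+\zeta_{s_0}/2)\,nN_{g_a}}
\]
is negative on this cycle. The cycle bounds in $Q\times\PP$, because $\PP$
is convex and $n\ge1$. On the kernel of $(\Var\tilde F)'$ we have
\[
X''(\phi)=\|\phi\|^2-\frac n{\Var_\nu\tilde F+\eps'}
\Bigl|\int\phi\tilde F\,d\nu\Bigr|^2 .
\]
The subtracted form has trace less than $n$, so it has at most $n-1$
eigenvalues $\ge1$. Hence $X''$ is positive definite on a subspace of
codimension at most $n$.

By Lemma~\ref{morse}, the cycle bounds in $\{X<\eps\}$. For small $\eps$
this set lies in $\{X_{s_0}<0\}$, by \eqref{crude}. We conclude by
Lemma~\ref{reduce}.
\end{proof}

\section{Index estimate}\label{sindex}

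We now show that $X_s$ has index at most $n$ wherever the test carries a
definite amount of information and can hardly be improved. Put
\[
L=\exp(\eta^{-2}),\qquad\tau=L^{-5},\qquad\sigma=L^{-15},\qquad
\varrho_L(y)=y-L\tanh(y/L).
\]
Note that $|\varrho_L'(y)|\le\min(1,|y|/L)$ and $|\varrho_L(y)|\le y^2/L$.
Given $s$ and a test $\kappa$, put
\[
\beta_k=b_k/s,\qquad\alpha_k=(1-\beta_k)_+,\qquad
\lambda_k=\sqrt{\alpha_k/\beta_k}.
\]
An \emph{$R$-modification} of $\kappa$ is a test obtained by one of the
following changes. Here $|w|=1$, $|y_0|\le R$, and $f$ is a smooth function
with $|f|\le1$ and $\|f\|_{C^2}\le R$, in a fixed $C^2$ norm on $M$.
\begin{itemize}
\item[(M1)] $F$ is replaced by $0$ or by $\sqrt2F$.
\item[(M2)] Each $b_k$ is replaced by $(1+\tau)b_k$.
\item[(M3)] $F$ is replaced by $(F,\varrho_L(w\cdot F-y_0))$.
\item[(M4)] $F$ is replaced by $(F,f)$.
\item[(M5)] Each $G_k$ is replaced by $(G_k,\tau\lambda_kf)$.
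\end{itemize}

\begin{proposition}\label{index}
If $\eta$ is small enough in terms of $n,b_0,p_*,\zeta,s_1$, then for every
family of tests there is a number $R$ with the following property. Let
$s\in[s_0,s_1]$, let $\kappa$ belong to the family, let $g\ge h_\kappa$ be
a metric and let $\nu\in\PP$. Put $\gamma=(1+\zeta_s)N_g(\nu)$. Assume that
\begin{itemize}
\item[(i)] $2s\,\II_\kappa(\nu)\ge2\zeta_s(1+nN_g(\nu))-\sigma$;
\item[(ii)] $\Phi_s(\kappa,g,\nu)\ge-\sigma$, and
$\Phi_s(\kappa',g,\nu)\le2\sigma$ for all $R$-modifications $\kappa'$.
\end{itemize}
Then $\Var_\nu F\le n\gamma+1$, and there is a space of tangent functions
of codimension at most $n$ on which $H_g'=0$ and
\[
X_s''(\phi)\ge\sqrt\eta\,(1+\gamma)\|\phi\|^2 .
\]
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities tending to $0$ with $\eta$, at a rate that
depends only on $n,b_0,p_*,\zeta,s_1$. Norms of differentials are taken in
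$g$. By (ii), no modification increases $\Phi_s$ by more than $3\sigma$.

\smallskip\noindent
\emph{Step 1: consequences of near optimality.} Put
\[
A=\gamma\sum\theta_kb_k\int\tr_gJ_k\,d\nu\le n\gamma,\qquad
\Gamma=s\sum\theta_k\alpha_k\le s\sum\theta_k(1-b_k)_+ .
\]
The change $F\mapsto\sqrt2F$ and the bound $\tr_gh_\kappa\le n$ give
\begin{equation}\label{varF}
\Var_\nu F\le n\gamma-A+3\sigma .
\end{equation}
Since $\ell(b)-\ell((1+\tau)b)\ge\tau((1-b)_+-\tau)$, the change (M2) gives
$n\sum\theta_k(1-b_k)_+\le A+o(1)$. Thus
\begin{equation}\label{Gamma}
n\Gamma\le sA+o(1).
\end{equation}
The change $F\mapsto0$, together with $\ell(b_k)\le(1-b_k)_+/b_0$, gives
$2s\,\II_\kappa\le CA+\zeta_s+o(1)$. Comparing with (i), we obtain
\begin{equation}\label{Alarge}
A\ge c(1+\gamma),\qquad\gamma\ge c,\qquad\II_\kappa\le C(1+\gamma).
\end{equation}
For the functions $f$ appended to $F$ in (M3) and (M4) we get
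\begin{equation}\label{poincare}
\Var_\nu f\le\gamma\int|df|^2d\nu+3\sigma .
\end{equation}
Finally $\sum\theta_kb_k\lambda_k^2=\Gamma$, so (M5) and
Lemma~\ref{info}(d) give
\begin{equation}\label{posterior}
s\sum\theta_k\lambda_k^2W_k(f)\le\gamma\Gamma\int|df|^2d\nu+CL^{-5}.
\end{equation}

\smallskip\noindent
\emph{Step 2: an eigenvalue problem.} On the functions of mean zero in
$L^2(\nu)$ consider the nonnegative form
\[
\mathcal Q(\phi)=\Bigl|\int\phi F\,d\nu\Bigr|^2+s\sum\theta_k\rho_k(\phi).
\]
It is compact by Lemma~\ref{info}(f). By \eqref{hessN} and
Lemma~\ref{info}(b), on the kernel of $H_g'$ we have
$\frac12X_s''(\phi)\ge(\gamma-2\eta)\|\phi\|^2-\mathcal Q(\phi)$. So it
suffices to show that $\mathcal Q$ has at most $n-1$ eigenvalues above
$\gamma-\sqrt\eta(1+\gamma)$.

Suppose that it has $n$ of them. Their sum is at most $\Var_\nu F+n$, so
\eqref{varF} and \eqref{Alarge} force $\gamma\le C$. Consequently
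\begin{equation}\label{omega}
\int(1-\omega)\,d\nu=\eta\,\II_\kappa\le C\eta .
\end{equation}
Let $\phi$ be a unit eigenfunction for one of these eigenvalues $\Lambda$.
Then $c\le\Lambda\le C$ and $\Lambda\ge\gamma-o(1)$. With
$v=\int\phi F\,d\nu$, $\bar F=\int F\,d\nu$ and $y=s\sum\theta_kT_k\phi$,
we have
\begin{equation}\label{eigen}
\begin{aligned}
\Lambda\phi&=v\cdot(F-\bar F)+\omega y-\int\omega y\,d\nu,\\
\Lambda&=|v|^2+s\sum\theta_k\rho_k(\phi).
\end{aligned}
\end{equation}
Also $\int y^2\omega\,d\nu\le1$. We shall prove that
\begin{equation}\label{claim}
|v|^2\ge\gamma-\Gamma-o(1).
\end{equation}
Summing \eqref{claim} over $n$ orthonormal eigenfunctions gives
$\Var_\nu F\ge n\gamma-n\Gamma-o(1)$. By \eqref{varF} and \eqref{Gamma}
this means $(1-s)A\le o(1)$, which contradicts \eqref{Alarge} and finishes
the proof.

\smallskip\noindent
\emph{Step 3: truncation.} Write $v=|v|w$ with $|w|=1$, and apply
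\eqref{poincare} to $f=\varrho_L(w\cdot(F-\bar F))$. Since $|dF|^2\le g$
and $\Var_\nu F\le C$, we obtain $\|f\|=o(1)$. Together with
\eqref{eigen}, \eqref{omega} and Lemma~\ref{info}(e), this shows that
$\phi$ is the sum of a function bounded by $CL$ and a function of norm
$o(1)$. Hence $\hat\phi=L^2\tanh(\phi/L^2)$ satisfies
\[
\|\phi-\hat\phi\|=o(1),\qquad|d\hat\phi|\le|d\phi|,\qquad
|\hat\phi|\le L^2 .
\]
By \eqref{Gamma} we have $\Gamma\le s_1\gamma+o(1)$, and so
$\Lambda^2-\gamma\Gamma\ge c$. Put
\[
\chi=\bigl(\Lambda^2(2-\omega)-\gamma\Gamma\bigr)^{1/2}.
\]
Then $c\le\chi\le C$, and $|d\chi|\le C\sqrt\eta$ by Lemma~\ref{info}(c).
By \eqref{omega}, $\chi$ differs from a constant by $o(1)$ in $L^2(\nu)$.

By Lemma~\ref{info}(f) and \eqref{eigen}, the functions $\hat\phi/L^2$ and
$\chi\hat\phi/(L^2\max\chi)$ are bounded in $C^2$ independently of $s$,
$g$, $\nu$ and the member of the family. We take $R$ larger than this bound
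and than $\max|F|$ over the family. Then \eqref{posterior} applies to the
first function and \eqref{poincare} to the second. From \eqref{posterior}
we get
\begin{equation}\label{posterior2}
s\sum\theta_k\lambda_k^2W_k(\phi)\le\gamma\Gamma\int|d\phi|^2d\nu+o(1).
\end{equation}

\smallskip\noindent
\emph{Step 4: the gradient of $\phi$.} Let $V_k(x)$ be the variance of
$\psi_k$ for $m_{k,x}$. The Cauchy--Schwarz inequality gives
$(dT_k\phi)^2\le V_kJ_k$. Differentiate \eqref{eigen} and apply
Cauchy--Schwarz again, using
$|dF|^2+s\sum\theta_k\beta_kJ_k=h_\kappa\le g$. This yields, pointwise,
\[
\Lambda|d\phi|\le\Bigl(|v|^2+\omega^2s\sum\frac{\theta_kV_k}{\beta_k}
\Bigr)^{1/2}+|y|\,|d\omega| .
\]
In $L^2(\nu)$ the first term is bounded by $C$, and the second by
$C\sqrt\eta$ thanks to Lemma~\ref{info}(c). In particular
$\int|d\phi|^2d\nu\le C$. Square, multiply by $2-\omega$ and integrate.
Since $(2-\omega)\omega\le1$, using \eqref{omega} we find
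\begin{equation}\label{gradient}
\Lambda^2\int(2-\omega)|d\phi|^2d\nu\le
|v|^2+s\sum\frac{\theta_k}{\beta_k}\int V_k\,\omega\,d\nu+o(1).
\end{equation}

Put $z=\int\phi^2\omega\,d\nu=\rho_k+W_k\le1$ and
$E_k=\int(T_k\phi-\alpha_k\phi)^2\omega\,d\nu$, where $\rho_k$ and $W_k$
are evaluated at $\phi$. Compute the squared norm of $\psi_k-\alpha_k\phi$
for the joint measure in two ways, conditioning on $x$ or on the output:
\[
\int V_k\,\omega\,d\nu+E_k=(1-\alpha_k)^2\rho_k+\alpha_k^2W_k .
\]
If $\beta_k\le1$ we divide by $\beta_k=1-\alpha_k$, and if $\beta_k>1$ we
use $\alpha_k=0$. In both cases
\[
\frac1{\beta_k}\int V_k\,\omega\,d\nu+E_k\le
\rho_k-\alpha_kz+\lambda_k^2W_k .
\]
Insert this in \eqref{gradient}, and use \eqref{eigen} and
\eqref{posterior2}. With $E=s\sum\theta_kE_k$, the result is
\begin{equation}\label{upper}
\int\chi^2|d\phi|^2d\nu+E\le\Lambda-\Gamma z+o(1).
\end{equation}

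On the other hand $\int\chi\hat\phi\,d\nu=o(1)$. So \eqref{poincare},
applied to the multiple of $\chi\hat\phi$ from Step~3, gives
\[
\int\chi^2|d\phi|^2d\nu\ge\frac1\gamma\int\chi^2\phi^2d\nu-o(1)
=\frac{\Lambda^2}\gamma(2-z)-\Gamma-o(1).
\]
Comparison with \eqref{upper} yields
\[
E+\Bigl(\frac{\Lambda^2}\gamma-\Gamma\Bigr)(1-z)\le
\Lambda\Bigl(1-\frac\Lambda\gamma\Bigr)+o(1)\le o(1).
\]
Both terms on the left are nonnegative, so $E=o(1)$. Therefore
$s\sum\theta_k\rho_k\le\Gamma z+\sqrt E\le\Gamma+o(1)$, and \eqref{claim}
follows from \eqref{eigen}.
\end{proof}

\section{Filling by measures}\label{sfill}

\begin{proposition}\label{step}
For all sufficiently small $\eta$, the statement $(S_{s_1})$ holds.
\end{proposition}

\begin{proof}
By Proposition~\ref{start}, it suffices to deduce $(S_{s+\delta})$ from
$(S_s)$ whenever $s_0\le s<s+\delta\le s_1$ and $\delta\le\eta\sigma^2/4$.
We verify the assumption of Lemma~\ref{reduce}. Let families with
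$h_{\kappa(a)}\le g_a$ be given, and let $R$ be as in
Proposition~\ref{index}.

The data $w,y_0,f$ of the $R$-modifications range over a precompact set,
when $f$ is measured in $C^1$. By Lemma~\ref{info}(f) and \eqref{amgm},
there are finitely many families of modifications $\kappa_j(a)$ such that,
at every $(a,\nu)$, the inequalities $\Phi_s(\kappa_j)\le\sigma$ for all
$j$ imply $\Phi_s(\kappa')\le2\sigma$ for all $R$-modifications $\kappa'$.
Put
\[
X=X_{s+\delta},\qquad Z_0=X_s-\delta\sigma,\qquad
Z_j=X+\sigma\bigl(\Phi_s(\kappa_j)-\sigma\bigr),
\]
and let $\Omega$ be the set where all the $Z$'s are negative. The set
$\Omega\cap\{X<0\}$ is admissible. Since
$\zeta_{s+\delta}-\zeta_s\ge2\delta\zeta_s/s$ and $\II_\kappa\le1/\eta$,
\begin{equation}\label{diff}
X-X_s\le2\delta\Bigl(\II_\kappa-\frac{\zeta_s}s(1+nN_g)\Bigr)
\le\frac{\sigma^2}2 .
\end{equation}
It follows that $\Omega$ contains the set where $\Phi_s(\kappa)$ and all
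the $\Phi_s(\kappa_j)$ are less than $\delta\sigma$. By $(S_s)$, the set
$\Omega$ fills.

Consider a point of $\Omega$ with $X>0$. There $\Phi_s(\kappa_j)<\sigma$
and $\Phi_s(\kappa)\ge X_s\ge-\sigma$, which gives hypothesis (ii) of
Proposition~\ref{index}. Moreover $X-X_s>-\delta\sigma$, which by
\eqref{diff} gives (i). Restrict to the subspace provided by that
proposition. The map in each $\kappa_j$ has variance at most
$2\Var_\nu F+1$. So \eqref{hessN} and Lemma~\ref{info}(b) give, on this
subspace,
\[
(X-X_s)''\ge-4\delta\|\phi\|^2,\qquad
\Phi_s(\kappa_j)''\ge-C(1+\gamma)\|\phi\|^2 .
\]
For small $\eta$ we have $4\delta+C\sigma<\sqrt\eta$. Hence $X''$, $Z_0''$
and all the $Z_j''$ are positive definite on the subspace. By
Lemma~\ref{morse}, $\{X_{s+\delta}<\eps\}$ fills for every $\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{measures}]
By \eqref{legendre} and the compactness of $P$, every neighbourhood of
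$\EE$ contains an open set of the form
\[
U=\Bigl\{\nu\in P:\ 2I_{p^l}(\nu)<n\ell(b_l)+tb_l\int\tr_gJ_{p^l}\,d\nu
+\eps\ \text{ for all }l\Bigr\},
\]
with $\eps>0$ and finitely many partitions $p^l$ and numbers
$b_l\in(0,1]$. Choose $p_*$ and $b_0$ below all the $p^l_i$ and $b_l$,
respectively. Let $\kappa_l$ be the test with $F=0$ and the single
quadruple $(1,b_l,p^l,0)$.

Apply $(S_{s_1})$ with $Q$ a point. We have $N_g\le t$ and
$\II_{\kappa_l}\ge p_*^\eta I_{p^l}$, and the functions $I_{p^l}$ and
$\tr_gJ_{p^l}$ are bounded. Thus, if $1-s_1$ and $\zeta$ are small and then
$\eta$ is small, $U\cap\PP$ fills. Finally, a sufficiently concentrated
family $\nu_x$ is linearly homotopic in $U$ to the family of Dirac masses.
\end{proof}

\section{Mean distance and concentration}\label{smean}

Write $D(\nu)=\iint d(x,y)\,d\nu(x)\,d\nu(y)$.

\begin{proposition}\label{mean}
Every $\nu\in\EE$ satisfies $D(\nu)\le\frac\pi2\sqrt{nt}$ and, for $u>0$,
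\begin{equation}\label{tail}
(\nu\otimes\nu)\{d\ge D(\nu)+u\}\le e^{-u^2/4t}.
\end{equation}
\end{proposition}

\begin{proof}
Up to a null set, divide $M$ into finitely many Borel sets of diameter at
most $\eps$ and of masses $\mu_j>0$. Pick a point $y_j$ in each, and a
smooth function $u_j$ with $|du_j|\le1$ and $|u_j-d(\cdot,y_j)|\le\eps$.
For $\rho>0$ let
\[
\Psi(\rho)=\min_p\Bigl\{\sum_j\int u_jp_j\,d\nu+\rho\,I_p(\nu)\Bigr\},
\]
where $p$ runs over the measurable families $p_j\ge0$ with $\sum p_j=1$ and
$\int p_j\,d\nu=\mu_j$. The function $\Psi$ is concave. The indicators of
the chosen sets show that $\Psi(0+)\le2\eps$. Pinsker's inequality shows
that $\Psi(\infty)=\sum\mu_j\int u_j\,d\nu\ge D(\nu)-2\eps$.

The convex function
$(a_j)\mapsto\int\log\sum e^{a_j-u_j/\rho}\,d\nu-\sum a_j\mu_j$ is coercive
modulo constants. At its minimum, the partition
\[
p_j=\frac{e^{a_j-u_j/\rho}}{\sum_ie^{a_i-u_i/\rho}}
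\]
satisfies the constraints, and by Gibbs' inequality it realizes
$\Psi(\rho)$. Its Fisher tensor is $\rho^{-2}$ times the covariance of the
$du_j$ for the weights $p_j$, so $\tr_gJ_p\le\rho^{-2}$. Wherever $\Psi$ is
differentiable, $\Psi'(\rho)=I_p(\nu)$. Hence \eqref{efro} gives
\[
D(\nu)-4\eps\le\frac n2\int_0^\infty\log\Bigl(1+\frac t{n\rho^2}\Bigr)
d\rho=\frac\pi2\sqrt{nt}.
\]

Next, apply \eqref{efro} to the partition $(\eps f,1-\eps f)$, with $f>0$
smooth, and let $\eps\to0$. We obtain the logarithmic Sobolev inequality
\[
\int f\log\frac f{\int f\,d\nu}\,d\nu\le\frac t2\int\frac{|df|^2}f\,d\nu .
\]
By Herbst's argument \cite[Section~5.1]{Le}, every $1$-Lipschitz function
$f$ of mean zero satisfies $\int e^{\lambda f}d\nu\le e^{t\lambda^2/2}$.
Using this in each variable in turn gives
$\iint e^{\lambda(d-D(\nu))}d\nu\,d\nu\le e^{t\lambda^2}$, and \eqref{tail}
follows from Markov's inequality.
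\end{proof}

\section{Filling radius inequality}\label{sradius}

We consider nonempty finite graphs in which every vertex counts as its own
neighbour. The \emph{clique complex} of such a graph has a simplex for each
set of pairwise adjacent vertices. For completeness we recall the proof of
the following criterion from \cite{Kah}.

\begin{lemma}\label{kahle}
If any $2k+2$ vertices, not necessarily distinct, have a common neighbour,
then the clique complex is $k$-connected.
\end{lemma}

\begin{proof}
We use the nerve theorem \cite{Bj}: if a complex is covered by subcomplexes
whose nonempty $j$-fold intersections are $(k-j+1)$-connected, then it is
$k$-connected if and only if the nerve is. Argue by induction on $k$, the
case $k=-1$ being trivial. Cover the complex by the closed stars of its
vertices, which are cones. For $2\le j\le k+2$, an intersection of $j$
stars is the clique complex of a graph in which any $2k+2-j$ vertices have
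a common neighbour. Since $2k+2-j\ge2(k-j+1)+2$, it is
$(k-j+1)$-connected. The nerve contains every simplex with at most $2k+2$
vertices, so it is $k$-connected.
\end{proof}

\begin{lemma}\label{clique}
Let $\Sigma$ be the clique complex of a graph on $Y$, viewed inside the
simplex of probability measures on $Y$. Let $U$ be the set of measures
$\mu$ for which the non-adjacent pairs have $(\mu\otimes\mu)$-measure less
than $1/(8n+8)$. Then $H_n(\Sigma)\to H_n(U)$ is injective.
\end{lemma}

\begin{proof}
For $\mu\in U$, let $A(\mu)$ be the set of vertices whose non-neighbours
have $\mu$-measure at most $1/(4n+4)$. Markov's inequality gives
$\mu(A(\mu))>\frac12$, with a uniform margin on compact subsets of $U$. If
$\mu\in\Sigma$, then $A(\mu)$ contains the support of $\mu$.

A chain in $U$ with boundary in $\Sigma$ is carried by a map
$f:(W,W_0)\to(U,\Sigma)$, where $W$ is a finite $(n+1)$-dimensional
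complex. Subdivide $W$ finely. For each simplex $\Delta$ of $W$ put
$A_\Delta=\bigcup_{w\in\Delta}A(f(w))$, and fix $\mu\in f(\Delta)$. The
non-neighbours of any $2n+2$ vertices of $A_\Delta$ have total
$\mu$-measure at most $\frac12$, up to an error that is small with the mesh.
So these vertices have a common neighbour in $A(\mu)\subset A_\Delta$.

By Lemma~\ref{kahle}, the subcomplex of $\Sigma$ spanned by $A_\Delta$ is
$n$-connected. These subcomplexes increase with $\Delta$, and they contain
$f(\Delta)$ when $\Delta\subset W_0$. Hence $f|_{W_0}$ extends, one
skeleton at a time, to a map $W\to\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $r>\frac\pi4\sqrt{nt}+\sqrt{t\log(8n+8)}$. By Proposition~\ref{mean},
\[
(\nu\otimes\nu)\{d\ge2r\}<\frac1{8n+8}\qquad\text{for all }\nu\in\EE .
\]
Take a finite set $Y\subset M$ and a continuous partition of unity
$(\varphi_y)_{y\in Y}$, with $\varphi_y$ supported in the $\eps$-ball
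about~$y$. Declare $y,y'$ adjacent if $d(y,y')\le2r+2\eps$. The continuous
map $\nu\mapsto(\int\varphi_y\,d\nu)_y$ sends $M$ into $\Sigma$, and $\EE$
into the open set $U$ of Lemma~\ref{clique}. By Theorem~\ref{measures} and
that lemma, the image of $[M]$ in $H_n(\Sigma)$ is zero.

Map $\Sigma$ to $L^\infty(M)$ by sending the barycentre of each simplex
$\Delta$ to
\[
\tfrac12\Bigl(\max_{y\in\Delta}d(y,\cdot)+\min_{y\in\Delta}d(y,\cdot)\Bigr),
\]
where $y$ runs over the vertices, and extending linearly on the barycentric
subdivision. The displayed function is within $r+\eps$ of $d(y,\cdot)$ for
every vertex $y$ of $\Delta$. The simplices of a flag share a vertex, so
the image lies within $r+\eps$ of $M$. The composite
$M\to\Sigma\to L^\infty(M)$ is within $\eps$ of the standard embedding.
Therefore $\FillRad(M)\le r+\eps$, which proves \eqref{main1}.

Now let $i$ be an isometric embedding of $M$ in a Banach space, and let
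$r>\frac\pi2\sqrt{nt}$. The barycentre $\int i\,d\nu$ depends continuously
on $\nu\in P$, and lies within $D(\nu)$ of $i(M)$. By
Proposition~\ref{mean}, $\{D<r\}$ is a neighbourhood of $\EE$. So $i_*[M]$
vanishes in the open $r$-neighbourhood of $i(M)$. Represent $[M]$ by a
smooth triangulation. Subdividing and straightening a singular filling
gives a Lipschitz chain in the same neighbourhood with this boundary, and
hence a rectifiable current modulo~$2$. This proves \eqref{main2}.
\end{proof}

Corollary~\ref{cor} follows from \eqref{lower} and \eqref{main1}.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{info}]
Among probability measures $m$, the measure $\bar m_k$ minimizes
$\int\KL(m_{k,x}|m)\,d\mu$. Thus $I(\mu')\le\int K_\mu\,d\mu'$ for all
$\mu'$, and the first variation of $I$ at $\mu$ is $K_\mu$. Along
$(1+\tau\phi)\mu$, the derivative of $\log\bar m_k$ is $\psi_k$ minus the
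$\mu$-average of $\phi$. Hence
\begin{equation}\label{hessI}
-I''(\phi)\le\sum\theta_k\rho_k(\phi)\le\int\phi^2d\mu ,
\end{equation}
where $\psi_k$ and $\rho_k$ are computed with $\mu$ in place of
$\omega\nu$.

(a) By \eqref{hessI}, the second variation of the functional in
\eqref{defI} in a direction $\dot\omega$ is at least
$(\eta^{-1}-1)\int\dot\omega^2/\omega\,d\nu$. So the functional is strictly
convex. Its Euler equation says that $u=\log\omega$ is a fixed point of
$u\mapsto-\eta K_{e^u\nu}$. This map is $2\eta$-Lipschitz on $C(M)$. It is
also smooth in $u$, in $\nu$ and in the parameter, since the derivatives of
$\log\bar m_k(i,z)$ grow at most polynomially in $z$. The contraction
principle gives existence, uniqueness and smooth dependence. Substituting
the Euler equation in \eqref{defI} gives the stated value. If all $G_k$
vanish, then $K_{\omega\nu}\le\log(1/p_*)$, so $\omega\ge p_*^\eta$ and
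\[
\II_\kappa(\nu)\ge\int K_{\omega\nu}\,\omega\,d\nu\ge p_*^\eta I(\nu).
\]

(b) Let $\tilde\phi\,\omega\nu$ be the derivative of the minimizing measure
$\omega\nu$ in the direction $\phi$, and write $\rho=\sum\theta_k\rho_k$.
By the Euler equation and \eqref{hessI},
\[
\II_\kappa''(\phi)\ge-\rho(\tilde\phi)
+\frac1\eta\int(\tilde\phi-\phi)^2\omega\,d\nu .
\]
Now use
$\rho(\tilde\phi)\le(1-\eta)^{-1}\rho(\phi)+\eta^{-1}\rho(\tilde\phi-\phi)$.

(c) View $K_k=\KL(m_{k,x}|\bar m_k)\ge0$ as a function of $p=p^k(x)$ and
$y=G_k(x)$. Since $\log\bar m_k(i,z)+|z|^2/2$ is convex in $z$, the Hessian
of $K_k$ in $y$ is at most the identity. Hence $|\nabla_yK_k|^2\le2K_k$.
Since $\bar m_k(i,z)\ge p_*\bar m_k(j,z)$ for all $i,j$, the derivatives
$\partial K_k/\partial p_i$ differ from one another by at most
$2\log(1/p_*)$. As $\sum dp_i=0$ and $(\sum|dp_i|)^2\le J_{p^k}$, we get
$dK_k^2\le C(1+K_k)J_k$. By Cauchy--Schwarz, $K=\sum\theta_kK_k$ satisfies
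$dK^2\le C(1+K)h_\kappa$. It remains to use $\omega=e^{-\eta K}$ and
\begin{equation}\label{omegaK}
\omega(1+K)\le1/\eta .
\end{equation}

(d) Let $Y$ be a centred random variable with $|Y|\le C$, let $Y'$ be an
independent copy, and let $Z$ be an independent standard Gaussian. The
mutual information of $Y$ and $\tau Y+Z$ equals $\frac{\tau^2}2\Var Y$
minus the relative entropy of $\tau Y+Z$ with respect to $Z$. The latter
lies between $0$ and the $\chi^2$-divergence
$\mathbb Ee^{\tau^2YY'}-1\le C\tau^4$. Apply this conditionally on each
output. By the chain rule, for $\mu(M)\le1$, passing from $\kappa$ to
$\kappa'$ increases $I(\mu)$ by
\[
\frac{\tau^2}2\sum\theta_k\lambda_k^2W_k^\mu(f)+O(\tau^4),\qquad
W_k^\mu(f)=\min_{|\psi|\le1}\iint(f-\psi)^2\,dm_{k,x}\,d\mu ,
\]
where $\psi$ runs over functions of the output. So the new minimizer
$\omega'$ minimizes the old functional up to $C\tau^2$. The convexity
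estimate in (a), with $\omega,\omega'\le1$, gives
$\|\omega'-\omega\|\le C\tau$. Hence
$W_k^{\omega'\nu}(f)\ge W_k(f)-C\tau$, and (d) follows.

(e) Let $r_k=dm_{k,x}/d\bar m_k$. Split the integral defining $T_k\phi$
over $\{r_k\le L^2\}$ and $\{r_k>L^2\}$; this defines $u_1$ and $u_2$.
Since $\int\psi_k^2\,d\bar m_k\le2$, we have $|u_1|\le2L$. Markov's
inequality gives $m_{k,x}\{r_k>L^2\}\le(1+K_k)/\log L$. By Cauchy--Schwarz
and \eqref{omegaK},
\[
u_2^2\le\frac{\omega}{\eta\log L}\sum\theta_k\int\psi_k^2\,dm_{k,x}.
\]
Integration against $\nu$ gives the bound on $\|u_2\|$.

(f) In this part constants may depend on the family, or on the bounded set
of maps $G_k$. The density $\bar m_k(i,z)$ lies between
$C^{-1}e^{-C|z|}$ and $Ce^{C|z|}$ times the standard Gaussian density,
whatever the measure $\mu$. The $x$-derivatives of $m_{k,x}$ satisfy the
same upper bound. So $K$ and its derivatives are bounded, $\omega\ge c$,
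and $\int\psi_k^2\,d\bar m_k\le C$. Differentiation under the integral sign
and Cauchy--Schwarz then bound the derivatives of $T_k\phi$. The same
density bounds show that $I(\mu)$ is Lipschitz in the $G_k$, uniformly for
$\mu(M)\le1$. Since one may restrict to $\omega\le1$ in \eqref{defI}, this
also holds for $\II_\kappa$.
\end{proof}

\end{document}
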